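\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}[theorem]{Result}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\eqd}{\stackrel{d}{=}}
\newcommand{\convd}{\stackrel{d}{\rightarrow}}
\newcommand{\Aut}{\mathrm{Aut}(\D)}
\newcommand{\Tr}{\mathrm{Tr}}
\renewcommand{\phi}{\varphi}

\title{From random measures to \\ hyperbolic determinantal zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Leading up to the theorems}
For every real $\alpha>0$ the unit disk carries a determinantal point process $\X_\alpha$ with kernel
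\[
\frac{1}{(1-z\bar w)^{\alpha+1}}\qquad\mbox{with respect to}\qquad \frac{\alpha}{\pi}(1-|z|^2)^{\alpha-1}dm(z).
\]
Its law is invariant under the conformal automorphisms of the disk, and it has $\alpha$ points per unit of hyperbolic area. When $\alpha$ is an integer, $\X_\alpha$ is the zero set of a function made of Gaussians, and $\alpha$ is the size of a matrix. What takes the place of the matrix for other values of $\alpha$? Our answer is a random measure.
\begin{itemize}
\item For every real $\alpha>1$, we show that $\X_\alpha$ is the zero set of $\sum g_kp_k(z)$. Here the $g_k$ are independent complex Gaussians and the $p_k$ are the orthonormal polynomials of an independent random measure. The measure comes from a gamma process by an explicit change of density and a passage to the limit.
\item We show that this range cannot be enlarged. For $\alpha<1$, no invariant mixture of Gaussian analytic functions has $\X_\alpha$ as its zero set, except for mixtures in which the Gaussians have no effect on the zeros.
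\item The mechanism does not need symmetry. It also produces determinantal processes with general subharmonic potentials, on the sphere and on the disk.
\end{itemize}
The facts about determinantal processes that we use are listed in the Appendix. This section recalls what is known and explains where the construction comes from.

\vspace{2mm}
\noindent{\bf Notations:} $\D$ is the unit disk, $\D_s=\{|z|<s\}$, and $\Aut$ is the group of conformal automorphisms of $\D$. We write $m$ for Lebesgue measure and $dA=\pi^{-1}(1-|z|^2)^{-2}dm$ for hyperbolic area. The variables $g_k$ are i.i.d.\ standard complex Gaussians, $\theta$ is uniform on $[0,2\pi]$, and both are independent of whatever else is present. We put $\f(z)=\sum_{k\ge0}g_kz^k$. The zero set of $h$, with multiplicities, is $Z(h)$. The Hardy space $H^2$ has the monomials as an orthonormal basis. The \emph{Gaussian element} of a Hilbert space of analytic functions is $\sum g_ke_k$, where $(e_k)$ is an orthonormal basis; its covariance is the reproducing kernel. To \emph{bias} a law by a function is to multiply it by that function and normalize. Analytic functions converge locally uniformly, and finite measures converge weakly.

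\vspace{2mm}
The starting point is the following pair of theorems.

\begin{result}[Peres and Vir\'ag \cite{pv}]\label{res:pv}
$Z(\f)\eqd\X_1$.
\end{result}

\begin{result}[Krishnapur \cite{kri}]\label{res:kri}
If $G_0,G_1,\ldots$ are independent $n\times n$ matrices with i.i.d.\ standard complex Gaussian entries, then the zeros of $\det(G_0+zG_1+z^2G_2+\ldots)$ have the law of $\X_n$.
\end{result}

Krishnapur asked for a zero set interpretation of $\X_\alpha$ at non-integer $\alpha$. One was found recently.

\begin{result}[Fang, Guo, Hou and Zhou \cite{fghz}]\label{res:fghz}
Let $\alpha>0$, and let $\lambda_1,\ldots,\lambda_N\in\D$ have density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^2\prod_j(1-|\lambda_j|^2)^{\alpha-1}$. Then $N^{\alpha/2}\prod_j\frac{z-\lambda_j}{1-z\bar\lambda_j}$ converges in distribution to a random analytic function with zero set $\X_\alpha$. The limit is M\"obius covariant, and is determined by its zeros up to an independent uniform phase. For integer $\alpha$ it has the law of the determinant in Result~\ref{res:kri}.
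\end{result}

We write $F_\alpha$ for this function, rescaled so that $\E\log|F_\alpha(0)|=0$. It is constructed from the points: one samples $\X_\alpha$ and forms a regularized Blaschke product. Results~\ref{res:pv} and~\ref{res:kri} go in the other direction, from Gaussians to points, and Result~\ref{res:fghz} leaves open whether this is possible at non-integer $\alpha$.

A single Gaussian analytic function (GAF) is not enough. Abreu \cite{abreu} proved that a nondegenerate GAF with Hermitian determinantal zeros is $\f$, up to a zero-free factor and a change of variable. On the other hand, Krishnapur and Vir\'ag \cite{kv} showed that the infinite Ginibre ensemble in the plane is the zero set of a GAF whose covariance is itself random. We adopt their point of view.

\begin{definition}\label{def:rgaf}
A \emph{randomized GAF} on $\D$ is a pair $(K,f)$, where $K\not\equiv0$ is a random covariance kernel and, given $K$, the function $f$ is a centered complex GAF with covariance $K$. It is \emph{invariant} if the law of the random measure $\frac1{4\pi}\Delta\log K(z,z)$, which is the conditional intensity of $Z(f)$, is invariant under $\Aut$. It is \emph{trivial} if $K$ has rank one almost surely.
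\end{definition}

In the trivial case $f=g_0h$ with $h$ determined by $K$, so the zeros are fixed before any Gaussian is drawn. By Weierstrass's theorem every invariant point process arises in this way, so this case must be set aside. The determinant in Result~\ref{res:kri} is a nontrivial invariant randomized GAF, as one sees by conditioning on all rows but one. That description, too, needs $n$ to be an integer.

\vspace{2mm}
\noindent{\bf Negative powers are Laplace transforms:} Here is the idea, in heuristic form. Formally, $\X_\alpha$ is $\X_1$ biased by $\prod_\lambda(1-|\lambda|^2)^{\alpha-1}$. By Green's formula, and ignoring boundary terms, this product over the zeros of $\f$ equals
\[
\exp\Big\{-(\alpha-1)\int\log|\f|^2\,dA\Big\}.
\]
If $\alpha>1$, this is a continuous product of \emph{negative} powers of $|\f(z)|^2$. A negative power of $x$ is a mixture of the functions $e^{-tx}$, and biasing a Gaussian law by $\exp\{-\int|\f|^2d\gamma\}$ keeps it Gaussian. So we should get a mixture of GAFs indexed by measures $\gamma$.

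The gamma process does the mixing at all points at once. For a nonatomic, locally finite measure $\nu$, the \emph{gamma process with shape $\nu$} is $\eta=\sum t_i\delta_{x_i}$, where the $(x_i,t_i)$ form a Poisson process with intensity $\nu(dx)\,t^{-1}e^{-t}dt$. Campbell's formula gives
\begin{equation}\label{eq:gamma}
\E\exp\Big\{-\int h\,d\eta\Big\}=\exp\Big\{-\int\log(1+h)\,d\nu\Big\}.
\end{equation}
This holds for all $h\ge0$. If $\nu$ is finite, it also holds for $h>-1$ with $\log(1+h)\in L^1(\nu)$; treat $\{h\ge0\}$ and $\{h<0\}$ separately, using independence. In particular, if $h\ge0$ and $\int\log(1+h)d\nu<\infty$, then $\int h\,d\eta<\infty$ almost surely (use $\epsilon h$ and let $\epsilon\downarrow0$). We use \eqref{eq:gamma} in the way that underlies the Markov--Krein identity of Cifarelli and Regazzini \cite{cr} and the infinite-dimensional Lebesgue measure of Tsilevich, Vershik and Yor \cite{tvy}.

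\section{Statements of the theorems}\label{sec:statements}
The main results are Theorems~\ref{thm:disk} and~\ref{thm:threshold}. We begin on the sphere, where no limit is needed. Whenever a measure $\mu$ is given, $p_0,p_1,\ldots$ are its orthonormal polynomials, obtained from $1,z,z^2,\ldots$ by Gram--Schmidt in $L^2(\mu)$.

\begin{theorem}\label{thm:sphere}
Let $\nu$ be a nonatomic measure on $\C$ of mass $n+1$, with $\int\log(1+|z|^2)d\nu<\infty$. Put $V(\lambda)=\int\log|z-\lambda|^2d\nu(z)$, and assume that $V(\lambda)-(n+1)\log(1+|\lambda|^2)$ is bounded. Take $\sigma=\eta/\eta(\C)$, where $\eta$ is the gamma process with shape $\nu$, and bias its law by
\[
1\Big/\det\Big(\int z^j\bar z^k\,d\sigma\Big)_{0\le j,k\le n}.
\]
Let $p_k$ be the orthonormal polynomials of the resulting random measure. Then the zeros of $g_0p_0+\ldots+g_np_n$ are determinantal, with Hilbert space $\mathrm{span}\{1,\ldots,z^{n-1}\}\subset L^2(e^{-V}dm)$.
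\end{theorem}

When $\nu$ is a multiple of spherical area, $e^{-V}=(1+|z|^2)^{-n-1}$ and we get the spherical ensemble of \cite{kri}.

Now let $\nu$ be a measure on $\D$ with bounded density, and let $\eta$ be the gamma process with shape $\nu$. The matrix $T_\eta=(\int z^k\bar z^jd\eta)_{j,k\ge0}$ is positive, and its trace $\int(1-|z|^2)^{-1}d\eta$ is almost surely finite. Define the random measure
\begin{equation}\label{eq:gammanu}
\gamma_\nu:=\ \eta\ \mbox{ biased by }\ \frac{e^{\eta(\D)}}{\det(I+T_\eta)}.
\end{equation}
We shall see that this weight has finite expectation.

\begin{theorem}\label{thm:disk}
Let $\alpha>1$ be real, and for $0<r<1$ let
\[
d\nu_r=\frac{(\alpha-1)r^2}{\pi(1-r^2|z|^2)^2}\,dm(z)\qquad\mbox{on }\D.
\]
There are constants $c_r>0$ such that, as $r\uparrow1$, the measures $c_r^{-2}\gamma_{\nu_r}$ converge in distribution to a finite random measure $\mu$ with full support. Let $p_k$ be its orthonormal polynomials. Then
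\[
K_\mu(z,w)=\sum_{k\ge0}p_k(z)\overline{p_k(w)}\qquad\mbox{and}\qquad F(z)=\sum_{k\ge0}g_kp_k(z)
\]
converge locally uniformly almost surely, and the following hold.
\begin{enumerate}
\item[(a)] The zeros of $F$ have the law of $\X_\alpha$. Moreover $F\eqd F_\alpha$. For integer $\alpha$, $F$ is in law a constant multiple of $\det(G_0+zG_1+\ldots)$.
\item[(b)] $(K_\mu,F)$ is an invariant randomized GAF of infinite rank.
\item[(c)] $|F|^2\mu$ is a gamma process with shape $(\alpha-1)A$, independent of $F$.
\end{enumerate}
\end{theorem}

Result~\ref{res:pv} has the same form, with $\mu$ the uniform measure on the unit circle and $p_k=z^k$. Below $\alpha=1$ there is no Gaussian model of this kind, nor of any other invariant kind.

\begin{theorem}\label{thm:threshold}
Let $\alpha>0$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\X_\alpha$ is the zero set of a nontrivial invariant randomized GAF.
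\item[(ii)] $F_\alpha$ has the law of $f$ for some randomized GAF $(K,f)$.
\item[(iii)] $\alpha\ge1$.
\end{enumerate}
\end{theorem}

Note that (i) assumes nothing about moments, about ergodicity, or about how $f$ itself transforms under $\Aut$. Theorem~\ref{thm:disk} is deduced from an exact statement about the measures \eqref{eq:gammanu}. Write
\[
b_\lambda(z)=\frac{|\lambda|}{\lambda}\,\frac{\lambda-z}{1-\bar\lambda z},\qquad \ell_z(\lambda)=-\log|b_\lambda(z)|^2,
\]
so that $\ell_z$ is the Green function of the disk, with $\Delta\ell_z=-4\pi\delta_z$.

\begin{theorem}\label{thm:general}
Let $\nu$ be a measure on $\D$ with bounded density, and put $U(\lambda)=\int\ell_z(\lambda)d\nu(z)$. Given $\gamma_\nu$, let $f_\nu$ be the Gaussian element of $H^2$ equipped with the squared norm $\|h\|_{H^2}^2+\int|h|^2d\gamma_\nu$.
\begin{enumerate}
\item[(a)] $f_\nu$ has the law of $\f$ biased by $\exp\{-\int\log|\f|^2d\nu\}$, and $|f_\nu|^2\gamma_\nu$ is a gamma process with shape $\nu$, independent of $f_\nu$.
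\item[(b)] $Z(f_\nu)$ is determinantal. Its Hilbert space consists of all analytic functions in $L^2(\D,e^Udm)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:sphere} is proved in Section~\ref{sec:sphere}, Theorem~\ref{thm:general} in Section~\ref{sec:general}, Theorem~\ref{thm:disk} in Section~\ref{sec:disk}, and Theorem~\ref{thm:threshold} in Section~\ref{sec:threshold}.

\begin{remark}
The function $F_\alpha$, its covariance under $\Aut$, the law of $F_\alpha(0)$ and the classification of covariant functions with zero set $\X_\alpha$ are due to Fang, Guo, Hou and Zhou \cite{fghz}. They build on the reconstruction of $|\f|$ from its zeros in \cite{pv} and on the regularized Blaschke products of Bufetov and Qiu \cite{bq}. Lemmas~\ref{lem:product}--\ref{lem:origin} below are versions of these facts, and we prove them because we need more general weights and a weaker integrability assumption. The argument of \cite{kv} for the Ginibre ensemble uses a Hessenberg reduction and a P\'olya urn, and so starts from a matrix model. Our construction starts from Result~\ref{res:pv}. We use Result~\ref{res:kri} only for the last sentence of Theorem~\ref{thm:disk}(a).
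\end{remark}

\section{Spherical ensembles with a general potential}\label{sec:sphere}
\begin{proof}[{\bf Proof of Theorem~\ref{thm:sphere}}]
By \eqref{eq:gamma}, $\sigma$ has finite moments almost surely. It has infinite support, so the determinant $D(\sigma)$ in the statement is positive. Given $\sigma$, the coefficients of $P=\sum_{k\le n}g_kp_k$ in the monomial basis have density $\pi^{-n-1}D(\sigma)\exp\{-\int|P|^2d\sigma\}$.

Following Hammersley \cite{ham}, write $P=a\prod_j(z-z_j)$. This substitution is $n!$-to-one, with Jacobian $|a|^{2n}\prod_{i<j}|z_i-z_j|^2$. Integrating out $a$, the density of the zeros in random order, given $\sigma$, is
\begin{equation}\label{eq:hammersley}
\pi^{-n}D(\sigma)\prod_{i<j}|z_i-z_j|^2\Big(\int h\,d\sigma\Big)^{-n-1},\qquad h(z)=\prod_{j=1}^n|z-z_j|^2.
\end{equation}
Before biasing, $\eta(\C)$ is a Gamma$(n+1)$ variable independent of $\sigma$. Hence, by \eqref{eq:gamma},
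\[
\E\Big(\int h\,d\sigma\Big)^{-n-1}=\E\exp\Big\{-\int(h-1)d\eta\Big\}=\prod_{j=1}^ne^{-V(z_j)}.
\]
Divide \eqref{eq:hammersley} by $D(\sigma)$ and take the expectation. The result is
\[
\pi^{-n}\prod_{i<j}|z_i-z_j|^2\prod_je^{-V(z_j)}.
\]
Its integral over $\C^n$ is $\E[1/D(\sigma)]$, and is finite by the assumption on $V$. So the biased law exists, and under it the zeros have density proportional to the last display. Fact~\ref{A:finite} of the Appendix completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}
We need to recover an analytic function from its zeros. The three lemmas that do this are stated here and proved in Section~\ref{sec:lemmas}.

Call a point process $\X$ on $\D$ \emph{tame with constant $C$} if it is determinantal with a projection kernel, is rotation invariant, and has intensity measure $\rho\le CA$. For bounded, compactly supported $h$, put $S_\X(h)=\sum_{\lambda\in\X}h(\lambda)-\int h\,d\rho$. By Fact~\ref{A:moments}, $S_\X$ extends linearly and continuously to $L^2(A)$, and
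\begin{equation}\label{eq:S}
\E|S_\X(h)|^2\le C\int|h|^2dA,\qquad
\E e^{S_\X(h)}\le\exp\Big\{C\int(e^h-1-h)dA\Big\}\quad(h\ge0).
\end{equation}
The second bound passes to general $h\ge0$ in $L^2(A)$ by truncation and Fatou's lemma. Since $\ell_{\phi(z)}\circ\phi=\ell_z$ for $\phi\in\Aut$, the functions $\ell_z$ all have the same finite norm in $L^2(A)$.

\begin{lemma}\label{lem:product}
Let $\X$ be tame with constant $C$.
\begin{enumerate}
\item[(a)] As $s\uparrow1$, the functions
\[
\Pi^s_\X(z)=\exp\Big\{-\int_{\D_s}\log|\lambda|\,d\rho\Big\}\prod_{\lambda\in\X\cap\D_s}b_\lambda(z)
\]
converge in probability to an analytic function $\Pi_\X$ with $Z(\Pi_\X)=\X$. For each $z$, almost surely,
\[
\log|\Pi_\X(z)|^2=M_\X(z)-S_\X(\ell_z),\qquad M_\X(z):=\int\log^+\frac{|z|^2}{|\lambda|^2}\,d\rho(\lambda).
\]
\item[(b)] For $0<p<1$ we have $\E|\Pi_\X(z)|^{-2p}\le C_pe^{-pM_\X(z)}$, where $C_p$ depends only on $p$ and $C$.
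\item[(c)] If $\X^{(n)}\convd\X$, all are tame with constant $C$, and the densities of the intensity measures converge pointwise, then $\Pi_{\X^{(n)}}\convd\Pi_\X$.
\end{enumerate}
\end{lemma}

We take $F_\alpha:=e^{i\theta}\Pi_{\X_\alpha}$ as our definition; by part (c) it agrees with the function of Result~\ref{res:fghz}, rescaled. For $\phi\in\Aut$ put $h^\phi=(\phi')^{\alpha/2}\,h\circ\phi$, with any branch of the power. When $\X\eqd\X_\alpha$ we have $\rho=\alpha A$ and $M_\X(z)=-\alpha\log(1-|z|^2)$, so
\begin{equation}\label{eq:logPi}
\log\big[(1-|z|^2)^\alpha|\Pi_\X(z)|^2\big]=-S_\X(\ell_z).
\end{equation}
Now $S_{\phi^{-1}\X}(\ell_z)=S_\X(\ell_{\phi(z)})$ and $1-|\phi(z)|^2=|\phi'(z)|(1-|z|^2)$. Therefore
\begin{equation}\label{eq:cov}
|\Pi_{\phi^{-1}\X}|=|\Pi_\X^\phi|\ \mbox{ almost surely},\qquad\mbox{and}\qquad F_\alpha^\phi\eqd F_\alpha.
\end{equation}

\begin{lemma}\label{lem:unique}
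Let $h$ be a random analytic function with $Z(h)\eqd\X_\alpha$ and $\E\log^+|h(0)|<\infty$, such that $|h^\phi|\eqd|h|$ for all $\phi\in\Aut$. Then $|h|=\xi\,|\Pi_{Z(h)}|$ for a positive random variable $\xi$. This variable is almost surely unchanged when $h$ is replaced by $h^\phi$, and is independent of $Z(h)$.
\end{lemma}

\begin{lemma}\label{lem:origin}
Let $Y=|F_\alpha(0)|^2$.
\begin{enumerate}
\item[(a)] $\E Y<\infty$.
\item[(b)] If $\alpha=n$ is an integer, then $\det(G_0+zG_1+\ldots)\eqd cF_n$ for a constant $c>0$. In particular $\f$ is in law a constant multiple of $F_1$.
\item[(c)] If $\alpha<1$, then $Y$ does not have the law of $Ru$ with $R\ge0$ and $u$ independent and $u$ uniform on $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:general}}]
We first find the zeros of the biased series. The function $U$ is continuous, and $0\le U(\lambda)\le C(1-|\lambda|^2)$ because $\int\ell_z(\lambda)dm(z)=\pi(1-|\lambda|^2)$. Put $\X=Z(\f)$. By Lemma~\ref{lem:origin}(b) and \eqref{eq:logPi},
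\[
\log|\f(z)|^2=\mbox{const}-\log(1-|z|^2)-S_\X(\ell_z).
\]
So $\log|\f|^2\in L^1(\nu)$ almost surely. Since $S_\X$ is bounded and linear, integration against $\nu$ gives
\begin{equation}\label{eq:weight}
\exp\Big\{-\int\log|\f|^2d\nu\Big\}=\mbox{const}\cdot e^{S_\X(U)}.
\end{equation}
This has finite expectation by \eqref{eq:S}.

Let $\X^N$ consist of $N$ points in $\D$ with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^2$. These processes are tame with constant $1$. They converge to $\X_1$, and their intensities increase to $A$. Approximating $U$ in $L^2(A)$ by continuous functions of compact support and using the first bound in \eqref{eq:S}, we get
\[
(\X^N,S_{\X^N}(U))\convd(\X,S_\X(U)).
\]
The second bound, applied to $2U$, shows that the variables $e^{S_{\X^N}(U)}$ are uniformly integrable. So $\X^N$ biased by $e^{S_{\X^N}(U)}$ converges to $\X$ biased by $e^{S_\X(U)}$. The former has density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^2\prod_je^{U(\lambda_j)}$. It is thus determinantal, with Hilbert space the polynomials of degree less than $N$ in $L^2(e^Udm)$. As $U$ is bounded, polynomials are dense in the analytic subspace. By Fact~\ref{A:conv}, the zeros of $\f$ biased by \eqref{eq:weight} have the law stated in (b). It remains to prove (a).

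Take $\f$ and the gamma process $\eta$ independent, and consider the weight
\[
W=\exp\Big\{\eta(\D)-\int|\f|^2d\eta\Big\}.
\]
For bounded $k\ge0$, formula \eqref{eq:gamma} with $1+h=(1+k)|\f|^2$ gives
\[
\E\Big[W e^{-\int k|\f|^2d\eta}\,\Big|\,\f\Big]=\exp\Big\{-\int\log|\f|^2d\nu\Big\}\exp\Big\{-\int\log(1+k)d\nu\Big\}.
\]
Taking $k=0$ shows that $\E W<\infty$. Under the joint law biased by $W$, the same formula shows that $\f$ is biased by \eqref{eq:weight}, and that $|\f|^2\eta$ is a gamma process with shape $\nu$, independent of $\f$.

Now condition on $\eta$ instead. Choose an orthonormal basis $(e_j)$ of $H^2$ which diagonalizes the form $\int|h|^2d\eta$. Its eigenvalues $t_j$ are those of $T_\eta$. Conditionally, $\f\eqd\sum g_je_j$, and for this series $\int|\f|^2d\eta=\sum t_j|g_j|^2$. Hence $\E[W\,|\,\eta]=e^{\eta(\D)}/\det(I+T_\eta)$, and biasing by $W$ replaces $g_j$ with $(1+t_j)^{-1/2}g_j$. The functions $(1+t_j)^{-1/2}e_j$ form an orthonormal basis for $\|h\|^2_{H^2}+\int|h|^2d\eta$. So the pair $(\f,\eta)$ biased by $W$ is $(f_\nu,\gamma_\nu)$, which proves (a).
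\end{proof}

\section{Hyperbolic ensembles with $\alpha>1$}\label{sec:disk}
Throughout this section $\delta=\alpha-1>0$. Letting $r\uparrow1$ in Theorem~\ref{thm:general} will show that $F_\alpha$ is conditionally Gaussian. The limiting covariance could be larger than $K_\mu$, since Gaussian modes might survive that are not limits of polynomials. We exclude this by counting dimensions per unit area, with the following deterministic lemma. Its proof is in Section~\ref{sec:trace}.

\begin{lemma}\label{lem:trace}
Let $\mu$ be a finite measure on $\D$ with infinite support and $\mu(\{0\})=0$, for which $K_\mu(z,z)=\sum|p_k(z)|^2$ is locally bounded. Put
\[
V_s=\int(1-|z|^2)^sK_\mu(z,z)\,d\mu(z).
\]
If $V_2<\infty$ and $\int(1-|z|^2)^{-\beta}d\mu<\infty$ for some $\beta>0$, then
\[
\liminf_{s\downarrow1}\,(s-1)V_s\ge\beta.
\]
\end{lemma}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:disk}}]
We define the pair $(F,\mu)$ so that (c) holds and $F\eqd F_\alpha$. We then show that $\mu$ is the asserted limit and that, given $\mu$, the function $F$ is a GAF with covariance $K_\mu$.

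\vspace{2mm}
\noindent{\bf The approximating functions:} The potential of $\nu_r$ is
\[
U(\lambda)=\delta\log\frac{1-r^2|\lambda|^2}{1-r^2},
\]
since both sides have Laplacian $-4\pi\nu_r$ and vanish on the circle. By Theorem~\ref{thm:general}, $\X^{(r)}=Z(f_{\nu_r})$ is the determinantal process of the analytic functions in $L^2(w_rdm)$, where $w_r=(1-r^2|z|^2)^\delta$. Its intensity has density
\[
\rho_r(z)=w_r(z)\sum_{k\ge0}\frac{|z|^{2k}}{\int_\D|\lambda|^{2k}w_r\,dm}.
\]
As $r\uparrow1$ the weights decrease to $w_1$ and the kernels converge locally uniformly, so $\X^{(r)}\convd\X_\alpha$. We also have
\begin{equation}\label{eq:rho}
\frac{\alpha r^2}{\pi(1-r^2|z|^2)^2}\le\rho_r(z)\le\frac{4^{\delta+2}}{\pi(1-|z|^2)^2}.
\end{equation}
For the lower bound, enlarge the domain of each integral from $\D$ to $\D_{1/r}$ and sum the series. For the upper bound, note that $w_r\ge4^{-\delta}w_r(z)$ on the disk with center $z$ and radius $(1-|z|)/2$, and apply the mean value inequality there. So the $\X^{(r)}$ are tame with a common constant.

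The law of $f_{\nu_r}$ has a density with respect to that of $\f$, and this density does not depend on the phase. By Lemma~\ref{lem:origin}(b), $f_{\nu_r}$ is therefore a constant times an independent uniform phase times the limit of the products $\Pi^s$ over its zeros, normalized using $A$. Normalizing with $\rho_r$ instead changes $\Pi^s$ by a deterministic factor. This factor converges as $s\uparrow1$, because both products converge in probability to limits that are nonzero at $0$. So there is a constant $c_r>0$ with
\[
F^{(r)}:=c_rf_{\nu_r}\eqd e^{i\theta}\Pi_{\X^{(r)}}.
\]
Lemma~\ref{lem:product} and \eqref{eq:rho} give $F^{(r)}\convd F_\alpha$, and
\begin{equation}\label{eq:neg}
\E|F^{(r)}(z)|^{-2p}\le C_p(1-r^2|z|^2)^{p\alpha},\qquad
\E|F_\alpha(z)|^{-2p}\le C_p(1-|z|^2)^{p\alpha}
\end{equation}
for $0<p<1$.

Put $\mu^{(r)}=c_r^{-2}\gamma_{\nu_r}$. By Theorem~\ref{thm:general}, $|F^{(r)}|^2\mu^{(r)}$ is a gamma process with shape $\nu_r$, independent of $F^{(r)}$. Given $\mu^{(r)}$, the function $F^{(r)}$ is the Gaussian element for
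\[
\|h\|_r^2=c_r^{-2}\|h\|_{H^2}^2+\int|h|^2d\mu^{(r)}.
\]
Let $K^{(r)}$ be its conditional covariance. Then $K^{(r)}(z,z)\le c_r^2/(1-|z|^2)$, so by \eqref{eq:cov} and Fatou's lemma,
\[
\frac{\E Y}{(1-|z|^2)^\alpha}=\E|F_\alpha(z)|^2\le\frac{\liminf_{r\uparrow1}c_r^2}{1-|z|^2}.
\]
Letting $|z|\to1$, we see that $c_r\to\infty$.

\vspace{2mm}
\noindent{\bf Convergence of the measures:} Let $F\eqd F_\alpha$, let $\eta$ be an independent gamma process with shape $\delta A$, and set $\mu=|F|^{-2}\eta$. This measure has full support and no atom at $0$. If $\eta'$ is a gamma process with shape $\nu$ and $h\ge0$ is an independent random function, then \eqref{eq:gamma} and the inequality $\log(1+x)\le x^p/p$ give
\begin{equation}\label{eq:frac}
\E\Big[1-e^{-\int h\,d\eta'}\Big]\le\frac1p\int\E[h^p]\,d\nu,\qquad0<p<1.
\end{equation}
If the right side is finite, then $\int h\,d\eta'<\infty$ almost surely. For $0\le\beta<\delta$, choose $p<1$ with $p(\alpha-\beta)>1$. Then \eqref{eq:neg} shows that
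\begin{equation}\label{eq:decay}
\int(1-|z|^2)^{-\beta}d\mu<\infty\quad\mbox{almost surely.}
\end{equation}
In particular $\mu$ is finite.

Let $r\uparrow1$ along a sequence, and couple the functions so that $F^{(r)}\to F$ almost surely. Since $\nu_r\le\delta A$, we may write $\eta=\eta_r+\eta_r'$ with gamma processes of shapes $\nu_r$ and $\delta A-\nu_r$, independent of the functions, and take $\mu^{(r)}=|F^{(r)}|^{-2}\eta_r$. The total variation of $\mu^{(r)}-\mu$ is at most
\[
\int h_r\,d\eta_r+\int|F|^{-2}d\eta_r',\qquad h_r=\big||F^{(r)}|^{-2}-|F|^{-2}\big|.
\]
Fix $p\in(1/\alpha,1)$ and apply \eqref{eq:frac} to each term. For the second, $\int(1-|z|^2)^{p\alpha}d(\delta A-\nu_r)\to0$ by dominated convergence. For the first, $\E h_r(z)^p\to0$ for each $z$, because \eqref{eq:neg} with a larger exponent gives uniform integrability. Also $\E h_r(z)^p\le2C_p(1-r^2|z|^2)^{p\alpha}$. So the integral of $\E h_r^p$ against $\nu_r$ over $\D_s$ tends to $0$, while the integral over $\D\setminus\D_s$ is at most a constant times $(1-r^2s^2)^{p\alpha-1}$. Let $r\uparrow1$ and then $s\uparrow1$. Both terms tend to $0$ in probability, and hence
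\[
(F^{(r)},\mu^{(r)})\convd(F,\mu).
\]

\vspace{2mm}
\noindent{\bf A limiting covariance:} If $\max_{|z|\le t}K^{(r)}(z,z)>M$, then $\max_{|z|\le t}|F^{(r)}|^2>M$ with conditional probability at least $e^{-1}$. Since the $F^{(r)}$ are tight as $r\uparrow1$, Montel's theorem shows that the $K^{(r)}$ are tight. Along a subsequence,
\[
(F^{(r)},\mu^{(r)},K^{(r)})\convd(F,\mu,K').
\]
Given $(\mu,K')$, the function $F$ is a GAF with covariance $K'$. To see this, pass to the limit in the identity
\[
\E\Big[\Phi\,e^{i\,\mathrm{Re}\sum_ja_jF^{(r)}(z_j)}\Big]=\E\Big[\Phi\,e^{-\frac14\sum_{j,k}a_j\bar a_kK^{(r)}(z_j,z_k)}\Big],
\]
where $\Phi$ is a bounded continuous function of $(\mu^{(r)},K^{(r)})$.

Every polynomial $q$ satisfies $|q(z)|^2\le K^{(r)}(z,z)\|q\|_r^2$. Since $c_r\to\infty$, in the limit $|q(z)|^2\le K'(z,z)\int|q|^2d\mu$. Therefore
\begin{equation}\label{eq:extremal}
K_\mu(z,z)=\sum_k|p_k(z)|^2=\sup_{q\ne0}\frac{|q(z)|^2}{\int|q|^2d\mu}\le K'(z,z).
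\end{equation}
In particular $\sum|p_k|^2$ is locally bounded, so the series for $K_\mu$ and $\sum g_kp_k$ converge locally uniformly almost surely.

\vspace{2mm}
\noindent{\bf Invariance:} As $\mu$ is finite, the supremum in \eqref{eq:extremal} may be taken over all $q$ analytic near $\overline\D$. This class is mapped onto itself by $q\mapsto q^\phi$. Let $\eta^\phi$ be the image of $\eta$ under $\phi^{-1}$, and put $\mu^\phi=|F^\phi|^{-2}\eta^\phi$. Then $\mu^\phi\eqd\mu$ by \eqref{eq:cov}, and $\int|q^\phi|^2d\mu^\phi=\int|q|^2d\mu$. Consequently
\begin{equation}\label{eq:Kcov}
K_{\mu^\phi}(z,z)=|\phi'(z)|^\alpha K_\mu(\phi(z),\phi(z)).
\end{equation}
It follows that the measure $K_{\mu^\phi}(z,z)d\mu^\phi$ is the image of $K_\mu(z,z)d\mu$ under $\phi^{-1}$. So the expectation of $K_\mu(z,z)d\mu$ is an invariant measure on $\D$.

\vspace{2mm}
\noindent{\bf Counting dimensions:} For $h\ge0$ we have
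\begin{equation}\label{eq:dim}
\E\int h(z)K'(z,z)\,d\mu=\E\int h|F|^2d\mu=\E\int h\,d\eta=\delta\int h\,dA.
\end{equation}
By \eqref{eq:extremal} and invariance, the expectation of $K_\mu(z,z)d\mu$ is $\kappa A$ for some $\kappa\le\delta$. Thus $\E V_s=\kappa/(s-1)$ for $s>1$, and in particular $V_2<\infty$ almost surely. By \eqref{eq:decay}, Lemma~\ref{lem:trace} applies for every $\beta<\delta$, and Fatou's lemma gives
\[
\kappa=\lim_{s\downarrow1}\E[(s-1)V_s]\ge\beta.
\]
So $\kappa=\delta$. Comparing with \eqref{eq:extremal} and \eqref{eq:dim}, we find that almost surely $K'(z,z)=K_\mu(z,z)$ for $\mu$-almost every $z$. Both sides are continuous and $\mu$ has full support, so they agree for all $z$. A kernel analytic in $(z,\bar w)$ is determined by its diagonal, and hence $K'=K_\mu$.

We have shown that $(\mu,F)\eqd(\mu,\sum g_kp_k)$. Parts (a) and (c) follow from the definition of $(F,\mu)$ and Lemma~\ref{lem:origin}(b). Part (b) follows from \eqref{eq:Kcov}, since $\log|\phi'|$ is harmonic and the $p_k$ are linearly independent.
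\end{proof}

\section{Hyperbolic ensembles with $\alpha<1$}\label{sec:threshold}
We use the following form of Calabi rigidity; see also \cite[Theorem 2.5.2]{book}.

\begin{result}[Sodin \cite{sodin}]\label{res:sodin}
If two GAFs on $\D$ have the same intensity measure of zeros, then one has the law of the other multiplied by a deterministic zero-free analytic function.
\end{result}

The plan is to draw two samples from the same covariance. All their linear combinations have zero set $\X_\alpha$, and this will force a uniform factor in the law of $|F_\alpha(0)|^2$.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:threshold}}]
If $\alpha\ge1$, then (i) and (ii) hold by Theorem~\ref{thm:disk}, or for $\alpha=1$ by Result~\ref{res:pv} and Lemma~\ref{lem:origin}(b). From now on let $\alpha<1$.

If (ii) holds, then $Y\eqd K(0,0)|g_0|^2$. An exponential variable is the product of a Gamma$(2)$ variable and an independent uniform one, so this contradicts Lemma~\ref{lem:origin}(c).

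Now let $(K,f)$ be an invariant randomized GAF with $Z(f)\eqd\X_\alpha$. We show that it is trivial. Let $f_1,f_2$ be conditionally independent copies of $f$ given $K$. For $v\in\C^2\setminus\{0\}$, the function $v_1f_1+v_2f_2$ has the conditional law of $|v|f$, so its zeros have the law of $\X_\alpha$.

\vspace{2mm}
\noindent{\bf Fixing the zero-free factor:} The pair $(Z(f_1),f_2/f_1)$ does not change when $f_1$ and $f_2$ are multiplied by the same zero-free function. By Result~\ref{res:sodin}, its conditional law depends on $K$ only through $\Delta\log K(z,z)$. Its law is therefore invariant under $\Aut$. Define analytic functions
\[
h_1=e^{i\theta}\Pi_{Z(f_1)},\qquad h_2=h_1\frac{f_2}{f_1},\qquad h_v=v_1h_1+v_2h_2.
\]
By \eqref{eq:cov}, the law of $(h_1,h_2)$ is invariant under all the maps
\begin{equation}\label{eq:maps}
(h_1,h_2)\mapsto e^{it}(h_1^\phi,h_2^\phi),\qquad t\in\mathbb R,\ \phi\in\Aut.
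\end{equation}
Also $Z(h_v)=Z(v_1f_1+v_2f_2)\eqd\X_\alpha$. Since $0\notin\X_\alpha$ almost surely, $K(0,0)>0$, and $f_2(0)/f_1(0)$ has the law of $g_1/g_0$. Hence $\E\log^+|h_v(0)|<\infty$, and Lemma~\ref{lem:unique} gives $|h_v|=\xi_v|\Pi_{Z(h_v)}|$.

\vspace{2mm}
\noindent{\bf Conditioning on invariant events:} Let $\I$ consist of the events determined by $(h_1,h_2)$ that are almost surely invariant under each map \eqref{eq:maps}. Then $\xi_v$ is $\I$-measurable. For $B\in\I$, the conditional probability $\P(B\,|\,Z(h_v))$ is an invariant function of $Z(h_v)$, and so is constant by Fact~\ref{A:ergodic}. Thus $Z(h_v)$ is independent of $\I$. It follows that, given $\I$, the variable $|h_v(0)|^2$ has the law of $\xi_v^2Y$.

Take a regular conditional law of $H=(h_1(0),h_2(0))$ given $\I$. It is invariant under $H\mapsto e^{it}H$. By Lemma~\ref{lem:origin}(a),
\[
Q(v)=\E\big[|v_1H_1+v_2H_2|^2\,\big|\,\I\big]
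\]
is a finite Hermitian form. Almost surely, the conditional law of $|v_1H_1+v_2H_2|^2$ is that of $Q(v)Y/\E Y$ for all $v$ in a countable dense set, and hence by continuity for all $v$.

Suppose that $Q$ is positive definite at such a sample point. After a linear change of coordinates in $\C^2$ we may assume that $Q(v)=|v|^2$. Then the conditional law of $v_1H_1+v_2H_2$ depends only on $|v|$. By the Cram\'er--Wold theorem, the conditional law of $H$ is invariant under the unitary group of $\C^2$. So $|H_1|^2$ has the law of $|H|^2u$, with $u$ uniform on $[0,1]$ and independent of $|H|$. But $|H_1|^2$ also has the law of $Y/\E Y$, which contradicts Lemma~\ref{lem:origin}(c).

Therefore $Q$ is almost surely degenerate, and there is an $\I$-measurable unit vector $v$ with $h_v(0)=0$ almost surely. The maps \eqref{eq:maps} preserve the law of $(h_1,h_2)$ and almost surely fix $v$. So $h_v(z)=0$ almost surely for each $z$, and $h_v\equiv0$. Thus $f_1$ and $f_2$ are almost surely linearly dependent. Two independent samples of a GAF of rank at least two are almost surely linearly independent, so $K$ has rank one almost surely.
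\end{proof}

\section{Proof of Lemma~\ref{lem:trace}}\label{sec:trace}
Write $\psi(z)=1-|z|^2$. Let $T_N$ be the operator defined by the form $\int\psi|q|^2d\mu$ on the polynomials of degree less than $N$, with the inner product of $L^2(\mu)$. Constants below may depend on $\mu$ and $\beta$, but not on $N$ or $s$.

\vspace{2mm}
\noindent{\bf The determinant:} Let $D(\cdot)$ denote Gram determinants in $L^2(\mu)$. Since $I-T_N$ corresponds to the form $\int|zq|^2d\mu$,
\[
\det(I-T_N)=\frac{D(z,\ldots,z^N)}{D(1,\ldots,z^{N-1})}
=\frac{\mathrm{dist}(z^N,\mathrm{span}\{1,\ldots,z^{N-1}\})^2}{\mathrm{dist}(1,\mathrm{span}\{z,\ldots,z^N\})^2}.
\]
The last denominator is at least $1/K_\mu(0,0)$. The numerator is at most $\int|z|^{2N}d\mu$, which is at most $CN^{-\beta}$ because $|z|^{2N}\psi^\beta\le(\beta/N)^\beta$. Thus
\begin{equation}\label{eq:det}
-\log\det(I-T_N)\ge\beta\log N-C.
\end{equation}

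\noindent{\bf The trace:} Choose $\epsilon>0$ with $\int_{\D_\epsilon}K_\mu(z,z)d\mu\le\frac12$. A polynomial $q$ of norm one satisfies $|q(z)|^2\le K_\mu(z,z)$, so $\int|zq|^2d\mu\ge\epsilon^2/2$. Hence the eigenvalues $t_j$ of $T_N$ lie in $[0,1-\epsilon^2/2]$. If $e_j$ are orthonormal eigenvectors, Jensen's inequality gives
\[
\sum t_j^2\le\sum\int\psi^2|e_j|^2d\mu\le V_2.
\]
Since $-\log(1-t)\le t+t^2/(1-t)$, we conclude from \eqref{eq:det} that $\Tr\,T_N\ge\beta\log N-C$. In terms of $\tau_k=\int\psi|p_{k-1}|^2d\mu$, this says
\begin{equation}\label{eq:partial}
\sum_{k=1}^N\tau_k\ge\beta\sum_{k=1}^N\frac1k-C\qquad\mbox{for all }N\ge1.
\end{equation}

\noindent{\bf Summation over $N$:} Let $s>1$. The numbers $N^{1-s}-(N+1)^{1-s}$ are positive and sum to $1$. Averaging \eqref{eq:partial} with these weights, and then using H\"older's inequality, we get
\[
\beta\zeta(s)-C\le\sum_{k\ge1}k^{1-s}\tau_k\le\Big(\sum_{k\ge1}\tau_k^s\Big)^{1/s}\zeta(s)^{1-1/s},
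\]
where $\zeta(s)=\sum k^{-s}$. By Jensen's inequality again, $\sum\tau_k^s\le V_s$. So for $s$ close to $1$,
\[
V_s\ge\zeta(s)\Big(\beta-\frac{C}{\zeta(s)}\Big)^s.
\]
Since $(s-1)\zeta(s)\to1$ as $s\downarrow1$, the lemma follows.\qed

\section{Proofs of Lemmas~\ref{lem:product}, \ref{lem:unique} and \ref{lem:origin}}\label{sec:lemmas}
\begin{proof}[{\bf Proof of Lemma~\ref{lem:product}}]
Fix $t<s_0<1$. For $|z|\le t$ and $|\lambda|\ge s_0$,
\[
L_z(\lambda)=\log|\lambda|+\log(1-z/\lambda)-\log(1-\bar\lambda z)
\]
is a logarithm of $b_\lambda(z)$. It is $O(1-|\lambda|)$, and its average over $\arg\lambda$ is $\log|\lambda|$. By rotation invariance, for $s_0\le s<s'<1$,
\[
\Pi_\X^{s'}(z)=\Pi_\X^s(z)\,e^{R_{s,s'}(z)},\qquad R_{s,s'}(z)=S_\X(L_z\mathbf 1_{s\le|\lambda|<s'}).
\]
The function $R_{s,s'}$ is analytic in $\D_t$, and $\E|R_{s,s'}(z)|^2=O(1-s)$ by \eqref{eq:S}. By the mean value inequality, for $t'<t$,
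\begin{equation}\label{eq:tail}
\E\sup_{\D_{t'}}|R_{s,s'}|^2=O(1-s),
\end{equation}
with a constant depending only on $t',t,s_0$ and $C$. This proves convergence, and shows that the limit has no zeros other than $\X$. Next,
\[
\log|\Pi^s_\X(z)|^2=-S_\X(\ell_z\mathbf 1_{\D_s})+\int_{\D_s}(\ell_0-\ell_z)d\rho.
\]
The angular average of $\ell_z(\lambda)$ is $-\log\max(|z|,|\lambda|)^2$, so the integral equals $M_\X(z)$ once $s>|z|$. This proves (a).

For (b), apply \eqref{eq:S} to $h=p\ell_z$. By invariance of $A$,
\[
\int(e^{p\ell_z}-1-p\ell_z)dA=\int_0^1\frac{x^{-p}-1+p\log x}{(1-x)^2}\,dx<\infty.
\]

For (c), fix $s$. The finite product is continuous at configurations with no point at $0$ or on $|\lambda|=s$, and the normalizing constants converge by dominated convergence. So $\Pi^s_{\X^{(n)}}\convd\Pi^s_\X$. The functions $\Pi^{s_0}_{\X^{(n)}}$ are bounded by a constant, and \eqref{eq:tail} is uniform in $n$. Hence the convergence in (a) is uniform in $n$, and (c) follows.
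\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:unique}}]
The function $v=\log|h/\Pi_{Z(h)}|$ is harmonic. By \eqref{eq:cov}, replacing $h$ with $h^\phi$ replaces $v$ with $v\circ\phi$. So the law of $v(z)$ does not depend on $z$, and $\E v(0)^+<\infty$.

For rational $t$, the function $\max(v,t)$ is subharmonic and has a finite expectation that does not depend on $z$. Its average over a circle centered at $0$, minus its value at $0$, is nonnegative with mean zero, and so vanishes almost surely. Using all rational radii, we see that $\max(v,t)$ is almost surely harmonic. If $v$ were not constant, this would fail for any $t$ in the interior of its range. So $v=\log\xi$ is constant in $z$, and $\xi$ is invariant.

Finally, for a Borel set $B$, the function $\P(\xi\in B\,|\,Z(h))$ is an invariant function of $Z(h)$. It is constant by Fact~\ref{A:ergodic}, which gives the independence.
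\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:origin}}]
Apply Lemma~\ref{lem:product}(c) to the $N$-point processes of Fact~\ref{A:radii}. We get
\[
\log Y\eqd\sum_{k\ge1}(\log Y_k-\E\log Y_k),\qquad Y_k\sim\mathrm{Beta}(k,\alpha)\mbox{ independent}.
\]
For $s>-k$,
\[
\E Y_k^s=\frac{\Gamma(k+s)\Gamma(k+\alpha)}{\Gamma(k)\Gamma(k+\alpha+s)},\qquad
\frac{d^2}{ds^2}\log\E Y_k^s=\psi_1(k+s)-\psi_1(k+\alpha+s),
\]
where $\psi_1=(\log\Gamma)''$. The last expression is $O(k^{-2})$, locally uniformly in $s$. So the series converges almost surely and in $L^2$, and $\log\E Y_k^s-s\E\log Y_k=O(k^{-2})$ for fixed $s$. By Fatou's lemma, $Y\eqd Y_1Y'$, where $Y'$ is independent of $Y_1$ and $\E(Y')^s<\infty$ for all $s>-2$. This proves (a).

For (b), let $h=\det(G_0+zG_1+\ldots)$. Each entry of the matrix is a copy of $\f$, and $(\phi')^{1/2}\f\circ\phi\eqd\f$ because the two have the same covariance. So $h^\phi\eqd h$ with $\alpha=n$. By Result~\ref{res:kri} (Result~\ref{res:pv} if $n=1$) and Lemma~\ref{lem:unique}, $|h|=\xi|\Pi_{Z(h)}|$ with $\xi$ independent of $Z(h)$. Gram--Schmidt shows that $|\det G_0|^2$ is a product of independent Gamma$(j)$ variables, $1\le j\le n$. Hence
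\[
\mathrm{Var}\log|h(0)|^2=\sum_{j=1}^n\psi_1(j)=\sum_{k\ge1}\big(\psi_1(k)-\psi_1(k+n)\big)=\mathrm{Var}\log Y,
\]
and $\xi$ is constant. Since $e^{it}h\eqd h$ for every $t$, the phase of $h(0)$ is uniform and independent of $Z(h)$. This proves (b).

For (c), suppose $Y\eqd Ru$. Then $R>0$ almost surely, and for $s>-1$,
\[
\E R^s=(1+s)\E Y^s=\frac{\Gamma(2+s)\Gamma(1+\alpha)}{\Gamma(1+\alpha+s)}\,\E(Y')^s.
\]
The right side is analytic for $\mathrm{Re}\,s>-2$. By Landau's theorem \cite[Chapter II, Theorem 5b]{widder}, the Laplace transform of a positive measure is singular at any finite endpoint of its interval of convergence. Applied to the law of $\log R$, this shows that $\E R^s$ is finite and given by the same formula for all $s>-2$. When $\alpha<1$ we may take $s=-1-\alpha$. The right side is then zero, while $\E R^s>0$. This is a contradiction.
\end{proof}

\section{Concluding remarks}
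Two questions remain open.
\begin{enumerate}
\item Theorem~\ref{thm:disk} describes $\mu$ as a limit of explicit laws, and also through the identity in part (c). Is there a direct formula for $\mu$, or for its orthonormal polynomials, in terms of independent random variables?

\item For $\alpha<1$, Theorem~\ref{thm:threshold} rules out invariant mixtures of GAFs, but not other constructions. Is there a simple non-Gaussian series with zero set $\X_\alpha$? By Lemma~\ref{lem:unique}, if it is covariant and $\log^+$-integrable, then its modulus is an independent multiple of $|F_\alpha|$.
\end{enumerate}

\section{Appendix: Facts about determinantal processes}
Let $\H$ be a closed subspace of $L^2(w\,dm)$ consisting of analytic functions, where $w$ is positive and continuous, and let $\mathbb K$ be its reproducing kernel. The determinantal process with Hilbert space $\H$ has joint intensities $\det(\mathbb K(z_i,z_j))_{i,j\le k}$ with respect to $w\,dm$. Write $\rho$ for its intensity measure. General references are \cite{hkpv,book}. By Hadamard's inequality, the $k$-th joint intensity is at most the product of the first intensities.
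\begin{enumerate}
\item\label{A:moments} The second joint intensity gives $\mathrm{Var}\sum h(\lambda)\le\int|h|^2d\rho$. For $u\ge0$, expanding the product and using Hadamard's inequality gives $\E\prod(1+u(\lambda))\le\exp\int u\,d\rho$.

\item\label{A:finite} If $\H=\mathrm{span}\{1,\ldots,z^{N-1}\}$, the process has $N$ points, with density proportional to $\prod_{i<j}|z_i-z_j|^2\prod_jw(z_j)$.

\item\label{A:conv} If the weights and kernels converge locally uniformly, the processes converge in distribution. Indeed, Hadamard's inequality permits passage to the limit in the series for the Laplace functional. This covers Hilbert spaces $\H_N$ that increase to a dense subspace of $\H$.

\item\label{A:radii} Take $w=(1-|z|^2)^{\alpha-1}$ on $\D$ in Fact~\ref{A:finite}. The squared moduli of the points have the law of $\{Y_1,\ldots,Y_N\}$, with $Y_k\sim\mathrm{Beta}(k,\alpha)$ independent \cite[Theorem 26]{hkpv}. As $N\to\infty$ these processes converge to $\X_\alpha$, and their intensities increase to $\alpha A$.

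\item\label{A:ergodic} $\X_\alpha$ is mixing under $\Aut$, so its invariant functions are almost surely constant. Indeed, $|\mathbb K(z,w)|^2/(\mathbb K(z,z)\mathbb K(w,w))=(1-|b_w(z)|^2)^{\alpha+1}$ tends to zero as the hyperbolic distance between $z$ and $w$ grows. The joint intensities on distant compact sets therefore factor asymptotically, and by Hadamard's inequality so do the Laplace functionals.
\end{enumerate}

\end{document}
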